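\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\CO{{\mathcal O}}
\def\CS{{\mathcal S}}
\def\CE{{\mathcal E}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\one{{\mathbf 1}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Grazing rays and resonances: a spectral gap for all strictly convex obstacles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exterior of any finite union of disjoint strictly convex obstacles in the plane has a resonance free strip at high frequency, in which the truncated resolvent is polynomially bounded. Neither the no-eclipse condition nor a pressure condition is assumed, so the trapped rays may graze the obstacles infinitely often. The proof uses a fractal uncertainty principle for sets which are porous only at some scales, and a decay estimate for a wave packet diffracted by a long sequence of edges.
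\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet Laplacian on $\Omega=\R^2\setminus\CO$, where
\begin{equation*}
\CO=\CO_1\cup\dots\cup\CO_N
\end{equation*}
is a union of pairwise disjoint compact convex sets with smooth boundaries of positive curvature. Nothing is assumed about their positions. The resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ continues meromorphically from $\im\lambda>0$ to $\re\lambda>0$, as an operator from $L^2_{\rm comp}$ to $L^2_{\rm loc}$. Its poles are the resonances (see \cite{DyZw}).

For Schr\"odinger operators, Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ} showed that a polynomial bound on the truncated resolvent amounts to propagation of singularities through the trapped set. They suggested carrying this point of view over to irregular situations, obstacles among them. For convex obstacles the irregularity comes from tangent rays. These are traditionally kept out of the trapped set by Ikawa's {\it no-eclipse condition}
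\begin{equation}\label{e:ecl}
\CO_k\cap\operatorname{conv}(\CO_i\cup\CO_j)=\emptyset\quad\text{for distinct }i,j,k .
\end{equation}
Without it, the flow need not be differentiable near the trapped set, its expansion rate may be unbounded, and trapped waves may be diffracted again and again. We show that singularities still propagate through the trapped set, in the following strong form.

\begin{theorem}\label{t:main}
There exist $\gamma_0,\lambda_0,C_1>0$ such that there is no resonance in
\begin{equation*}
\{\re\lambda\geq\lambda_0,\ -\gamma_0\leq\im\lambda\leq0\} .
\end{equation*}
In this set, for every $\chi\in C_0^\infty(\R^2)$,
\begin{equation}\label{e:main}
\|\chi R(\lambda)\chi\|\lesssim|\lambda|^{-1+C_1|\im\lambda|}\ln|\lambda| .
\end{equation}
\end{theorem}

The case $N=2$ is due to Ikawa \cite{Ik83}. For $N\geq3$, he obtained a strip in \cite{Ik88} under \eqref{e:ecl} and a second condition, which says that a topological pressure is negative (see also \cite{GaRi,NoZw,PeSt}). Zworski \cite{Zw17} conjectured that the pressure condition is unnecessary for hyperbolic trapped sets. Bourgain and Dyatlov \cite{BoDy} proved this for convex cocompact hyperbolic surfaces, through the fractal uncertainty principle introduced by Dyatlov and Zahl \cite{DyZa}. The result closest to ours is that of Vacossin \cite{Va}, who built on \cite{DJN} to remove the pressure condition for planar obstacles satisfying \eqref{e:ecl}. For a general configuration, the only bounds that we know of are Burq's exponential estimate \cite{Bu98} and the polynomial estimate outside a small set of frequencies of \cite{LSW}. Theorem \ref{t:main} removes both of Ikawa's conditions in the plane. Our method does not treat higher dimensions.

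On the real axis, \eqref{e:main} loses only a logarithm with respect to the non-trapping bound. This loss is already present for two obstacles \cite{Bu04}. It leads to the following smoothing effect.

\begin{corollary}\label{c:smooth}
For $\chi\in C_0^\infty(\R^2)$, $\psi\in C_0^\infty(]0,+\infty[)$ and $h$ small,
\begin{equation*}
\int_\R\|\chi e^{it\Delta}\psi(-h^2\Delta)u\|^2\,dt\lesssim h|\ln h|\,\|u\|^2 .
\end{equation*}
\end{corollary}

Indeed, by Stone's formula and \eqref{e:main}, the density of the spectral measure of $-\Delta$, truncated by $\chi$, is $O(h|\ln h|)$ at energies of size $h^{-2}$. One concludes with Plancherel's theorem in $t$, as in \cite{Bu04}.

The theorem applies for instance to any finite piece of a Lorentz gas, and to three discs one of which touches the periodic ray of the other two. It also applies to a cavity surrounded by discs with arbitrarily narrow gaps between them. Such a cavity cannot hold a sequence of resonances which approaches the real axis at high frequency.

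As in \cite{DyZa,DJN,Va}, we propagate slightly beyond the Ehrenfest time in both directions and apply an uncertainty principle. Grazing rays cause two new difficulties.

First, they may fragment a wave front so much that the relevant sets have no uniform porosity, and \cite{BoDy} does not apply. We prove a version (Proposition \ref{p:fup}) in which, at most scales, a point is either near a hole or in a very thin set. The choice may depend on the point on both sides of the Fourier transform. The induction on scales is inspired by \cite{BoDy}, and the unique continuation comes from Beurling's gap theorem.

Second, near a ray which grazes both in the past and in the future, the stable and unstable directions are discontinuous at the scale of a wave packet. There are few such packets, and we follow each of them through its successive diffractions (Lemma \ref{l:coh}). Each edge increases the $\dot H^s$ norm by a factor $1+O(s^2)$ only, whereas each reflection gains a factor $1-cs$.

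\section{Proof of Theorem \ref{t:main}}

We write $E(r)$ for the $r$-neighbourhood of a set $E$ and $D=-i\partial$. We set
\begin{equation*}
T=|\ln h|,\qquad P=-h^2\Delta,\qquad U(t)=e^{-it(P-1)/2h} .
\end{equation*}
The pseudodifferential calculus is used as in \cite{Zw12}.

\subsection{An uncertainty principle}

Consider a family of sets $X\subset\R$, each given with an integer $n$ and a function $H:X\times\{0,\dots,n\}\to\R\cup\{+\infty\}$, called the {\it depth}. The family is {\it admissible} if the following properties hold with uniform constants, for $n$ large in terms of the parameters.

\begin{enumerate}
\item[(A1)] For every $H_0$ there is $\nu>0$ such that, if $H(x,j)\leq H_0$, then $[x-e^{-j},x+e^{-j}]$ contains an interval of length $\nu e^{-j}$ disjoint from $X$.
\item[(A2)] For every $\varepsilon>0$ and every large enough $m$, there are $H_1$ and sets $Z_j$ such that
\begin{equation*}
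|Z_j(e^{-j}/m)\cap I|\leq m^{-1}(\ln m)^3|I|\quad\text{for all intervals $I$ of length }e^{-j},
\end{equation*}
and each $x\in X$ lies in $Z_j$ for all but $\varepsilon n$ of the indices $j$ with $H(x,j)\geq H_1$.
\end{enumerate}
These properties pass to subsets. A single point is admissible, with $H=+\infty$.

\begin{proposition}\label{p:fup}
If $X$ and $e^{-n}Y$ belong to an admissible family, then, for some $\beta>0$,
\begin{equation}\label{e:fup}
\|\one_{X(e^{-n})}(x)\one_{Y(1)}(D)\|\lesssim e^{-\beta n} .
\end{equation}
Moreover, $|X(e^{-n})\cap I|\lesssim e^{-2\beta n}$ for every interval $I$ of length $1$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{e:fup} with $Y=\{0\}$, applied to a band-limited function which is at least $1$ on $I$. We prove \eqref{e:fup} in four steps.

{\it Step 1: iteration.} It is enough to find real functions $\phi_j,\psi_j$, $0\leq j\leq n$, with $\phi_j(e^{-j}\cdot)$ and $\psi_j(e^j\cdot)$ bounded in $C_b^\infty$, such that
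\begin{equation}\label{e:weights}
\phi_j(x)+\psi_j(D)\leq1.01,\qquad\inf_X\sum_j\phi_j+\inf_Y\sum_j\psi_j\geq1.05\,n .
\end{equation}
Indeed, let $\Psi_j=\sum_{k\geq j}\psi_k$ and, for $c>0$ small,
\begin{equation*}
T_j=e^{-c\Psi_{j+1}(D)}e^{c\phi_j(x)}e^{c\Psi_j(D)} .
\end{equation*}
After a dilation by $e^j$, the derivatives of $\Psi_{j+1}$ are bounded and $|\Psi_{j+1}(\xi)-\Psi_{j+1}(\xi')|\lesssim\ln(2+|\xi-\xi'|)$. Thus $e^{c\Psi_{j+1}}$ is an order function, and the calculus gives $e^{-c\Psi_{j+1}}\phi_je^{c\Psi_{j+1}}=\phi_j+O(c)$ in norm. Therefore $T_j=1+c(\phi_j(x)+\psi_j(D))+O(c^2)$ has norm at most $e^{1.02c}$. Now
\begin{equation*}
T_n\cdots T_0=e^{c\sum\phi_j(x)}e^{c\sum\psi_j(D)} .
\end{equation*}
The first sum varies by $O(1)$ at scale $e^{-n}$, and the second by $O(1)$ at scale $1$. This gives \eqref{e:fup} with $\beta=0.03c$. In the same way, $X(e^{-n})$ and $Y(1)$ may be replaced by $X(Ce^{-n})$ and $Y(C)$.

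{\it Step 2: holes on both sides.} Fix $\nu>0$. Say that $X$ has a hole at $(x,r)$ if $[x-r,x+r]$ contains an interval of length $\nu r$ disjoint from $X$. Let $G$ be the set of $x\in X$ such that, for each $k\leq K$, there is a hole at $(x,e^i)$ for at least $k/100$ integers $i\in[0,k[$. Let $G'$ be the set of $\xi\in Y$ such that $Y$ has a hole at $(\xi,1)$. We claim that, for $K$ large, there are $\phi,\psi$ bounded in $C_b^\infty$ with
\begin{equation}\label{e:step2}
\phi(x)+\psi(D)\leq1.01,\qquad\phi\geq0.99\,\one_G\ \text{ on }X,\qquad\psi\geq0.99\,\one_{G'}\ \text{ on }Y .
\end{equation}

Let $W_z$ denote the phase space translations and $\varphi$ the normalized Gaussian. Let $\CK=(1+x^2+D^2)^{-1}$, which is Hilbert--Schmidt. Put $\Pi=\one_{\R\setminus X(\nu/4)}(x)$ and $\Pi'=\one_{\R\setminus Y(\nu/4)}(D)$. Given $R,\varepsilon>0$, we show that for $K$ large and $z\in G(R)\times G'(R)$,
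\begin{equation}\label{e:local}
|\<W_z^*f,\varphi\>|^2\leq\varepsilon\|\CK W_z^*f\|^2+K\|\CK W_z^*\Pi f\|^2+K\|\CK W_z^*\Pi'f\|^2 .
\end{equation}
Otherwise, take counterexamples with $K\to\infty$, translate them to $z=0$ and normalize $\|\CK f\|=1$. A subsequence converges weakly to a tempered distribution $f\neq0$. By a diagonal extraction, $\widehat f$ vanishes on an interval, and $f$ vanishes on intervals $I_i\subset[-2e^i,2e^i]$ of length $\nu e^i/2$ for infinitely many $i$.

Convolve $f$ with a test function of small support, and multiply it by a Schwartz function of small spectrum. We obtain an integrable function with the same properties, on slightly smaller intervals. Beurling's gap theorem \cite[Chapter VII]{Ko} states that a finite measure is zero if its Fourier transform vanishes on an interval and if it vanishes itself on disjoint intervals $I_i$ with $\sum|I_i|^2/(1+\operatorname{dist}(0,I_i)^2)=\infty$. So all these regularizations vanish and $f=0$. This contradiction proves \eqref{e:local}.

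Integrate \eqref{e:local} in $z$, using $\int\|\CK W_z^*f\|^2dz=C\|f\|^2$. The anti-Wick quantization is positive, and $\one_{G(R)}(x)+\one_{G'(R)}(\xi)-1\leq\one_{G(R)\times G'(R)}(x,\xi)$. Hence
\begin{equation*}
(\one_{G(R)}*|\varphi|^2)(x)+(\one_{G'(R)}*|\varphi|^2)(D)\leq1+C\varepsilon+CK(\Pi+\Pi') .
\end{equation*}
Choose $R$ large, then $\varepsilon$ small. Majorize $\Pi$ and $\Pi'$ by smooth functions which vanish on $X$ and $Y$, and move them to the left. This gives \eqref{e:step2}.

{\it Step 3: thin sets.} Let $m=e^\ell$. Assume that $Z(1/m)$ has density at most $\ell^3/m$ in the intervals of length $1$, and that $Z'(1)$ has density at most $\ell^{-4}$ in those of length $m$. Then
\begin{equation}\label{e:vol}
\|\one_{Z(1/m)}(x)\one_{Z'(1)}(D)\|^2\lesssim\ell^{-1} .
\end{equation}
To see this, let $f$ have its spectrum in $Z'(1)$, and cut it into pieces $f_k$ with spectrum in $[km,(k+1)m[$. There is $w\geq\one_{Z(1/m)}$, with spectrum in $[-m,m]$, such that $\int_Iw\lesssim\ell^3/m$ for all unit intervals $I$. Summing over a partition of $\R$ into such intervals,
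\begin{equation*}
\int w|f|^2\leq3\sum_k\int w|f_k|^2\lesssim\frac{\ell^3}m\sum_{k,I}\sup_I|f_k|^2\lesssim\frac{\ell^3}m\,\ell^{-4}m\sum_k\|f_k\|^2 .
\end{equation*}
The last inequality is Bernstein's, applied to $f_k$ multiplied by a bump adapted to $I$ with spectrum in $[-1,1]$. Two orthogonal projections satisfy $\Pi_1+\Pi_2\leq1+\|\Pi_1\Pi_2\|$. So, for $\ell$ large, there are smooth $\phi,\psi\geq0$, equal to $1$ on $Z$ and $Z'$, with $\phi(x)+\psi(D)\leq1.01$.

Let $Z''$ be the set of $\xi\in Y$ such that $Y$ has a hole at $(\xi,e^i)$ for at least $\ell/100$ integers $i\in[1,\ell]$. Then $Z''(1)$ has density $O_\nu(\ell^{-5})$ in any interval $I$ of length $m$. Indeed, each hole gives a Whitney interval $Q$ of $\R\setminus\overline Y$, of length comparable to $e^i$ and at distance $O(e^i)$ from $\xi$. Thus $\sum_Q\one_{C_\nu Q}\gtrsim_\nu\ell$ on $Z''(1)\cap I$, where the $Q$ are disjoint and contained in $CI$. By duality with the maximal function, this sum has $L^5$ norm $O_\nu(m^{1/5})$, which proves the assertion.

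{\it Step 4: conclusion.} Take $\varepsilon=10^{-3}$. Starting from $H^0=0$, let $\nu_i$ be given by (A1) for $H^i$. Let $m_i=e^{\ell_i}$ be large in terms of $\nu_i$, and let $H^{i+1}>H^i$ be given by (A2) for $m_i$. For a given point, fewer than $1/\varepsilon$ values of $i$ are such that $H^i<H(x,j)<H^{i+1}$ for more than $\varepsilon(n+1)$ indices $j$. We can therefore split $X$ and $Y$ into boundedly many subsets, and assume that the same $i\leq2/\varepsilon$ is free of this defect for all points of $X$ and $Y$.

Call an index {\it shallow} for a point if its depth is at most $H^i$, and {\it deep} if it is at least $H^{i+1}$. After a further splitting, we may assume for each of the two sets that all its points, or none of them, have at least $n/10$ deep indices.

We use the following form of Pliss' lemma. Consider the shallow indices which end a block of at most $K$ consecutive indices in which the proportion of shallow ones is below $1/100$. There are at most $n/100+O(K)$ of them, since a greedy choice covers them by disjoint such blocks. The same holds with ``begin'' in place of ``end''.

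Suppose that the points of both sets have fewer than $n/10$ deep indices. Define $\phi_j,\psi_j$ by Step 2, after the dilation by $e^j$. Both infima in \eqref{e:weights} then exceed $0.85\,n$.

Otherwise, exchanging $X$ and $Y$ by the Fourier transform if needed, the points of $X$ have at least $n/10$ deep indices. After the same dilation, apply Step 3 with $m=m_i$. We take for $Z$ the set $Z_j$ of $X$. We take for $Z'$ the union of $Z''$ and of the set given by (A2) for $Y$ at the scales between $1$ and $m$. The first infimum is then at least $0.099\,n$, and the second at least $0.98\,n$.

In both cases we set $\phi_j=\psi_j=0$ for the boundedly many $j$ which are too close to $0$ or $n$, and \eqref{e:weights} holds.
\end{proof}

\subsection{Rays}

Let $\ell_*\leq1$ be a positive lower bound for the distances between the obstacles, and let $B_0$ be a large ball containing them. Rays have unit speed and start at distance $\gtrsim1$ from $\CO$. They are reflected at transversal contacts and go straight on at tangencies. Reflections divide a ray into {\it legs} $r=0,1,\dots$ When an end of the last leg is needed, we cut it on leaving $2B_0$.

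Leg $r$ ends at time $\tau_r$, at a point of curvature $\kappa_r$ where it makes the angle $\alpha_r$ with the boundary. Let $d_r$ be the minimum of $1$, of $\sin^2\alpha_r$ (if the leg ends with a reflection), and of the distance from the leg to the obstacles which do not contain its ends. When it is small, $d_r$ is comparable to $|p|$, where $p$ is the signed distance from the line of the leg to a parallel tangent of some obstacle.

A {\it front} is a smooth family of rays $\mathbf x(\tau,\sigma)$ with $\partial_\sigma\mathbf x\perp\partial_\tau\mathbf x$. The signed length $q$ of $\partial_\sigma\mathbf x$ is a Jacobi field. This means that $q$ is continuous and affine on each leg, and that $\partial_\tau q$ jumps by $2\kappa_rq/\sin\alpha_r$ at $\tau_r$. The curvature of the front is $B=\partial_\tau q/q$. Let $J_r=q(\tau_r)$, and let $B_r^\pm$ be the curvatures just after and just before $\tau_r$. With $'=\partial_\sigma$, and up to signs, the reflection point moves with speed $J_r/\sin\alpha_r$ and
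\begin{equation}\label{e:der}
\tau_r'=J_r\cot\alpha_r,\qquad(\cos\alpha_r)'=\kappa_rJ_r+\partial_\tau q(\tau_r-0)\sin\alpha_r .
\end{equation}
Moreover, with $\ell_r=\tau_{r+1}-\tau_r\asymp1$,
\begin{equation}\label{e:rec}
B_r^+=B_r^-+\frac{2\kappa_r}{\sin\alpha_r},\qquad B_{r+1}^-=\frac{B_r^+}{1+\ell_rB_r^+},\qquad J_{r+1}=(1+\ell_rB_r^+)J_r .
\end{equation}
Finally, $p'=\pm q$, evaluated where the line passes the point of tangency. See \cite[Chapter 3]{CM} for these formulas.

If $0\leq B\lesssim1$ initially, then $B_r^-\asymp1$ for $r\geq1$ and
\begin{equation}\label{e:exp}
J_{r+1}\asymp J_r/\sin\alpha_r,\qquad J_{r+1}\geq(1+c)J_r .
\end{equation}
Two such fields with comparable initial values stay comparable. The {\it flat field} of a ray has initial data $q=1$, $\partial_\tau q=0$. A front defined for $|\sigma|\leq1$ is {\it dispersing} if initially $0<q\leq1$, either $B\equiv0$ or $B\asymp1$, and all the $\sigma$-derivatives of $\ln q$ and $B$ are bounded.

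\begin{lemma}\label{l:dist}
There is $c_0>0$ with the following property. Assume that the central ray of a dispersing front satisfies $E:=\sum_{r<n}J_r/d_r\leq c_0$. Then all its rays meet the same obstacles on the legs $r<n$, with comparable $J_r$ and $d_r$. For $k\geq1$ and $r<n$,
\begin{equation*}
|\partial_\sigma^k\tau_r|/\sin\alpha_r+|\partial_\sigma^k\ln\sin\alpha_r|+|\partial_\sigma^k\ln J_r|+|\partial_\sigma^k\ln B_r^+|\leq C_k .
\end{equation*}
In particular, the front is again dispersing at distance $\ell_*/2$ from the beginning of leg $n$. If initially $B\equiv0$ and $q$ is constant, $C_k$ may be replaced by $C_kE$.
\end{lemma}

\begin{proof}
Put $\varepsilon_r=J_r/d_r$, computed on the central ray. Suppose that $J_r$ and $\sin\alpha_r$ stay comparable to their central values, and that the derivatives of $\ln J_r$ and $B_r^-$ of order less than $k$ are bounded. By \eqref{e:der}, the derivatives of orders $1,\dots,k$ of $\kappa_r$ and $\ln\sin\alpha_r$ are $O_k(\varepsilon_r)$, and those of $\tau_r$ are $O_k(\varepsilon_r\sin\alpha_r)$.

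Let $b_r^k$ be the largest derivative of $B_r^-$ of order $1,\dots,k$, with $b_r^0=0$. Since $\partial B_{r+1}^-/\partial B_r^-=(1+\ell_rB_r^+)^{-2}\leq\vartheta<1$, we obtain from \eqref{e:rec}
\begin{equation*}
b_{r+1}^k\leq\vartheta b_r^k+C_k(b_r^{k-1}+\varepsilon_r+\varepsilon_{r+1}) .
\end{equation*}
By induction on $k$, $\sum_rb_r^k\lesssim_kb_0^k+E$. The derivatives of $\ln(J_{r+1}/J_r)$ are $O_k(b_r^k+\varepsilon_r+\varepsilon_{r+1})$, so they are summable too.

For $k=1$ and $c_0$ small, these estimates improve the comparability which was assumed. They also show that the legs move by $O(J_r)\ll d_r$, so no new contact appears. A continuity argument in $\sigma$ concludes the proof.
\end{proof}

\begin{lemma}\label{l:lin}
There is $A>0$ such that the following holds for $\Lambda$ large. Let $\gamma$ be a ray whose flat field satisfies $J_n\leq\Lambda$. For initial data $\rho$ within $\varepsilon\leq\Lambda^{-A}$ of those of $\gamma$, let $\gamma_\rho$ be the broken line which is reflected by the same first $n$ obstacles as $\gamma$ and ignores all other contacts.

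Then $\gamma_\rho$ is well defined. Along any segment of such data, parametrized by $[-1,1]$, the matrices which propagate $(q,\partial_\tau q)$ differ from those of $\gamma$ by $O_k(\varepsilon\Lambda^{A/2})$ in $C^k$. The ray issued from $\rho$ runs along $\gamma_\rho$ on each leg $r\leq n$ where its own flat field satisfies $J_r\leq\Lambda^2$.
\end{lemma}

\begin{proof}
By \eqref{e:exp}, $n\lesssim\ln\Lambda$ and $\sin\alpha_r\gtrsim1/\Lambda$ for $r<n$, and the propagation matrices of $\gamma$ are $O(\Lambda^3)$. As long as this last bound persists, \eqref{e:der} shows that the coefficients $\ell_r$ and $\kappa_r/\sin\alpha_r$ vary by $O(\varepsilon\Lambda^7)$. Duhamel's formula for the linear recursion then bounds the variation of the matrices by $\varepsilon\Lambda^C$. This closes the estimate if $A$ is large. Higher derivatives follow by induction in the same way.

The ray can leave $\gamma_\rho$ only by hitting an obstacle which $\gamma$ misses or grazes. It does so with $\sin^2\alpha\lesssim\varepsilon\Lambda^3$, and its next $J_r$ exceeds $\Lambda^2$ by \eqref{e:exp}.
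\end{proof}

We need one global fact. Consider a billiard of finite horizon on the torus, with disjoint smooth scatterers of positive curvature. Almost every point of any smooth unstable curve has a dense forward orbit without tangency. This combines ergodicity with the existence and absolute continuity of the stable manifolds through almost every point of the curve \cite[Chapters 4--6]{CM}. We obtain such a billiard by adding small discs outside $2B_0$ in a large torus. Hence
\begin{equation}\label{e:esc}
\text{every dispersing front contains a ray which escapes without tangency.}
\end{equation}

For a ray of a dispersing front, let $S=\sum_rJ_r/d_r$. This is $+\infty$ if the ray is trapped or has a tangency.

\begin{lemma}\label{l:adm}
Fix $\delta>0$. Consider fronts parametrized by $x$ in an interval, dispersing on each subinterval of length $2$, with initially $h\leq q\leq h^\delta$. For $\delta T\leq n\leq T$, let $X$ be the set of $x$, at distance at least $2$ from the ends of the interval, such that $S(x)>e^{9n/8}$. These sets form an admissible family.
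\end{lemma}

\begin{proof}
For $x\in X$ and $c_0e^{-9n/8}\leq\theta\leq1$, let $r(x,\theta)$ be the first $r$ such that $\theta\sum_{r'\leq r}J_{r'}/d_{r'}>c_0$. By \eqref{e:exp}, $\theta J_{r(x,\theta)}\lesssim1$. We define
\begin{equation*}
H(x,j)=-\ln\big(\theta J_{r(x,\theta)}\big),\qquad\theta=e^{-j} .
\end{equation*}

{\it Proof of {\rm(A1)}.} By Lemma \ref{l:dist}, $[x-\theta,x+\theta]$ reaches leg $r(x,\theta)$ as a dispersing front of width $\asymp e^{-H}$. For $H\leq H_0$, these fronts form a precompact family. By \eqref{e:esc}, each limit contains a ray which escapes without tangency, and this is an open condition. So there is a subinterval of length $\nu\theta$ on which $\theta S\leq1/\nu$, with $\nu=\nu(H_0)$. It is disjoint from $X$ for $n$ large.

{\it Proof of {\rm(A2)}.} Let $Z_j$ be the set of $x\in X$ such that
\begin{equation*}
H(x,j)\geq H_1,\qquad J_{r(x,\theta/m)}\leq m^{A'}J_{r(x,\theta)} .
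\end{equation*}
The function $\ln J_{r(x,\theta)}$ is monotone in $\theta$, with total variation $O(T)$. The second condition thus fails for $O(T/A')$ indices $j$, which is at most $\varepsilon n$ for $A'=A'(\varepsilon,\delta)$ large.

Let $|I|=\theta$. Choose $x_0\in Z_j\cap I$ with $r_0=r(x_0,\theta)$ maximal. By Lemma \ref{l:dist}, the whole of $I$ reaches leg $r_0$ as a front of width $O(e^{-H_1})$, and $\theta\sum_{r<r_0}J_r/d_r\lesssim1$ on $I$. Let $x\in Z_j\cap I$ and $r_1=r(x,\theta/m)$. For $m$ large, we get
\begin{equation*}
r_1\geq r_0,\qquad J_{r_1}\leq m^{A'}J_{r_0},\qquad\frac\theta m\sum_{r_0\leq r\leq r_1}\frac{J_r}{d_r}\geq\frac{c_0}2 .
\end{equation*}
This sum has $O(A'\ln m)$ terms, so one of its legs satisfies
\begin{equation}\label{e:thin}
d_r\lesssim A'(\ln m)\,\theta J_r/m .
\end{equation}
Apply Lemma \ref{l:lin}, starting on leg $r_0$, with $\Lambda=Cm^{A'}$ and $H_1$ large. We take for $\gamma$ the ray of $Z_j\cap I$ with the largest $r_1$. Up to their own leg $r_1$, all the rays of $Z_j\cap I$ then run along one smooth family of broken lines. On each leg of this family, the boundedly many relevant functions $p$ are monotone on $I$, with $|p'|\asymp J_r$. By \eqref{e:thin}, $Z_j\cap I$ is covered by $O(A'\ln m)$ intervals of length $O(A'(\ln m)\theta/m)$. This gives (A2) for $m$ large.
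\end{proof}

\subsection{Beams}

A {\it pulse} on a front is a function
\begin{equation*}
v=q^{-1/2}G(\tau,\sigma)e^{i\tau/h},
\end{equation*}
where $G$ is bounded in $C^\infty$ up to a fixed power of $h$. We require $G$ to be supported in $|\sigma|<1$ and in a $\tau$-interval of length $\ell_*/10$, at distance $\gtrsim1$ from $\CO$.

A {\it beam} is a front with $q>0$, and $q\lesssim1$ in $B_0$, whose rays meet the same obstacles transversally, at most $CT$ times, and then go to infinity. We also require, for some $\delta>0$ and all $k\geq1$, $i+j\geq1$,
\begin{equation}\label{e:beam}
\sin\alpha_r\geq h^{1/3},\quad|\partial_\sigma^k\tau_r|\leq C_k\sin\alpha_r,\quad|\zeta^i\partial_\tau^i\partial_\sigma^j\ln q|\leq C_{i,j},\quad\int_0^{O(T)}\frac{h\,d\tau}{q^2}\leq h^\delta .
\end{equation}
Here $\zeta(\tau)=\min(1,\min_r(\sin\alpha_r+|\tau-\tau_r|))$ is computed on the central ray. By Lemma \ref{l:dist}, a dispersing front with $q\geq h^{1/2-\delta}$ and central value $S\leq c_0$ is a beam.

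For all the beams below, \eqref{e:exp} bounds the number of reflections by $CT$ with $C$ depending only on $\CO$. We fix $t_0=C_0T$ so that they leave $2B_0$ before the time $t_0/4$. We also fix $\chi\in C_0^\infty(\R^2)$. The construction in the next lemma is the usual one along reflected rays \cite{Ik88}, with attention paid to small angles.

\begin{lemma}\label{l:wkb}
If $v$ is a pulse on a beam, then $\chi U(t)v=O(h^\infty)$ for $t\in[t_0/2,2t_0]$. The same holds for $\chi_*U(t_1)v$ in place of $v$, provided that $0\leq t_1\leq1$, that $\chi_*\in C_b^\infty$ is locally constant near $\CO$, and that $q=o(1)$ on the support of $U(t_1)v$.
\end{lemma}

\begin{proof}
On each leg, the Euclidean metric is $d\tau^2+q^2d\sigma^2$ and $\partial_\tau^2q=0$. We look for $U(t)v$ as the sum over the legs of
\begin{equation*}
(-1)^rq^{-1/2}G(\tau-t,\tau,\sigma)e^{i\tau/h} .
\end{equation*}
The Dirichlet condition holds if $G(s,\tau,\sigma)$ is continuous across $\tau=\tau_r(\sigma)$. The equation becomes
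\begin{equation}\label{e:transport}
\partial_\tau G=\frac{ih}2\CL G,\qquad\CL=(\partial_\tau+\partial_s)^2+\frac{B^2}4+q^{-1/2}\partial_\sigma q^{-1}\partial_\sigma q^{-1/2} .
\end{equation}
Let $G_0$ be the initial amplitude, viewed as a function of $(s,\sigma)$, and let
\begin{equation*}
G_{k+1}=\frac{ih}2\int_s^\tau\CL G_k\,d\tau' .
\end{equation*}
We measure amplitudes by the suprema of their derivatives $\zeta^i\partial_\tau^i\partial_\sigma^j\partial_s^l$ on each leg. By \eqref{e:beam}, $h\CL$ multiplies these seminorms by $O(h\zeta^{-2}+hq^{-2})$. The integral of this factor is $O(h^{2/3}T+h^\delta)$.

Differentiating the integral also produces boundary terms, either at $\tau$ or at some $\tau_r(\sigma)$. Each comes with a factor $O(\zeta)$, by \eqref{e:beam}. Since $q$ is slowly varying at the scale $\zeta$, it is bounded by the same integral over a neighbouring interval. Thus each step gains a fixed power of $h$.

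The asymptotic sum of the $G_k$ solves the problem up to $O(h^\infty)$ for $t\leq3t_0$. By Duhamel's formula and unitarity, it equals $U(t)v+O(h^\infty)$. For $t\geq t_0/2$, it is supported at distance $\gtrsim T$ from the origin.

For the last assertion, split $v$ into boundedly many pulses. We take them so short that each $U(t_1)v$ lies either in a region where $\chi_*$ is constant, or at distance $\gtrsim1$ from $\CO$. In the second case, $\chi_*U(t_1)v$ is again a pulse on the beam.
\end{proof}

\begin{lemma}\label{l:wide}
For $\delta>0$ there is $\beta>0$ with the following property. Let $v$ be a pulse on a front which is dispersing for $|\sigma|\leq4$, with $h^{1/2-\delta}\leq q\leq h^\delta$. Then there is a function $0\leq\theta(\sigma)\leq1$, whose support has measure $O(h^\beta)$, such that $\chi U(t)(1-\theta)v=O(h^\infty)$ for $t\in[t_0/2,2t_0]$.
\end{lemma}

\begin{proof}
Take $e^{-n}\asymp h^{\delta/2}$ and $X$ as in Lemma \ref{l:adm}. Cut $v$ with a partition of unity in $\sigma$ at the scale $e^{-3n/2}$. A piece whose interval contains a point outside $X$ lies on a beam, so Lemma \ref{l:wkb} applies to it. The other pieces are supported in $X(e^{-n})$, whose measure is bounded by Proposition \ref{p:fup}.
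\end{proof}

A {\it chart} is a small neighbourhood of a point of $S^*B_0$ at distance $\gtrsim1$ from $\CO$. We use Euclidean coordinates $(s,y)$ in which this point is the origin with direction $\partial_s$. A ray of the chart is labelled by its position and momentum $\rho=(y,\eta)$ at $s=0$. The slope $\delta\eta/\delta y$ of a tangent vector is a positive multiple, comparable to $1$, of the curvature $B$ of its Jacobi field.

On frequencies $|hD_y|\leq1/2$ we define the isometry
\begin{equation*}
(\CE f)(s,\cdot)=e^{is\sqrt{1-h^2D_y^2}/h}f(s,\cdot) .
\end{equation*}
Let $\psi(s)$ be a cutoff with small support. Let $\varphi(y)$ be a WKB state with a quadratic phase of bounded Hessian, and with an amplitude of width at least $h^{1/2-\delta}$. By stationary phase, $\CE(\psi\otimes\varphi)$ is then, modulo $O(h^\infty)$, a pulse on the front defined by the phase.

\subsection{Decay of one coherent state}

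Let $\varphi_\rho$ be the normalized Gaussian coherent state at $\rho$.

\begin{lemma}\label{l:coh}
There is $\beta_0>0$ such that $\|\chi U(t)\CE(\psi\otimes\varphi_\rho)\|\lesssim h^{\beta_0}$. This holds uniformly for $\rho$ in a chart, $|t-t_0|\leq2$, and $\psi$ in a bounded set of test functions with small support.
\end{lemma}

\begin{proof}
Let $M=h^{-\varepsilon_0}$. The exponents of $M$ below do not depend on $\varepsilon_0$, which is chosen small at the end.

{\it The model.} Follow the ray from $\rho$, but let it go straight on whenever its line is within $h^{1/4}$ of being tangent to the obstacle that it meets or passes. We call these places {\it edges}. Let $J(\tau)$ be the flat field of this broken line. We stop when the line leaves $2B_0$, or at distance $\ell_*/2$ from the beginning of the first leg with $J_r\geq M$. Up to there, there are $O(\ln M)$ reflections and edges, and $\int J^{-2}d\tau\lesssim1$.

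Consider the parallel rays at signed distance $\sqrt h\,\sigma$ from the first leg, for $|\sigma|\leq M^K$, reflected by the same obstacles. By Lemma \ref{l:dist}, they form a front with $q=\sqrt h\,J(\tau)(1+O(h^{1/4}M^C))$, and with corresponding bounds on the derivatives. Let $g(\tau,\sigma)$ solve
\begin{equation}\label{e:model}
\partial_\tau g=\frac i{2J^2}\partial_\sigma^2g .
\end{equation}
We say that $g$ is {\it localized} if it is $O(h^\infty)$ microlocally outside $|\sigma|,|D_\sigma|\leq M^{K-1}$. For such a $g$, set
\begin{equation*}
v[g](t)=\sum_r(-1)^rq^{-1/2}\widetilde\psi(\tau-t)g(\tau,\sigma)e^{i\tau/h} .
\end{equation*}
It satisfies the Dirichlet condition at the reflections. By \eqref{e:transport}, it solves the Schr\"odinger equation up to $O(h^{1/4}M^C)$ in $L^2$, as long as it does not meet an edge. Moreover, $\CE(\psi\otimes\varphi_\rho)=v[g](0)+O(h^{1/2})$ for some cutoff $\widetilde\psi$ and some Gaussian solution $g$ in a bounded set.

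Starting from this Gaussian, we define the {\it reference profile} $g$ by \eqref{e:model} between the edges. At the time $\tau_e$ of an edge, we multiply $g$ by the indicator function of the half-line of those $\sigma$ whose rays miss the obstacle. If no ray of the front is tangent, this indicator is identically $0$ or $1$, and what follows only simplifies.

{\it Bounds on the reference profile.} Multiplication by $\operatorname{sgn}(\sigma-\sigma_e)$ is unitary on $L^2$ and bounded on $\dot H^{1/4}$. By interpolation, its norm on $\dot H^s$ is at most $e^{Cs}$ for $0\leq s\leq1/4$. If an involution of a Hilbert space has norm at most $e^a$, the cosine of the angle between its two eigenspaces is at most $\tanh a$. The associated projections then have norm at most $\cosh a$. So each edge multiplies the $\dot H^s$ norm by at most $1+Cs^2$, a bound known from the theory of singular integrals with power weights \cite{GoKr}. Since \eqref{e:model} preserves this norm, we can fix $s>0$ so small that, at all times,
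\begin{equation}\label{e:Hs}
\|g\|_{\dot H^s}\lesssim M^{Cs^2}\leq M^{s/4} .
\end{equation}
The norm $\|\<\sigma\>^sg\|+\|g\|_{H^s}$ grows by a bounded factor between consecutive edges, so it is $O(M^C)$. Hence, for $K_0$ large, truncating $g$ smoothly to $|\sigma|,|D_\sigma|\leq M^{K_0}$ changes it by $O(M^{-1})$. By Hardy's inequality, $g$ also has norm $O(M^{-1})$ on any interval of length $4w$, where $w=M^{-K_0}$. We take $K=K_0+3$.

{\it Crossing an edge.} Suppose that the rays $\sigma>\sigma_e$ miss the obstacle. Up to $O(M^{-1})$, we write $g(\tau_e-0)=g_++g_-$, where $g_\pm$ is localized, smooth at the scale $w$ and supported in $\pm(\sigma-\sigma_e)\geq w$. We extend $g_\pm$ to nearby $\tau$ by \eqref{e:model}. Modulo $O(h^\infty)$, their supports spread by at most $w/4+M^C|\tau-\tau_e|$. In the coordinates of the front, the obstacle lies in
\begin{equation*}
\sigma\leq\sigma_e-c\,h^{-1/2}M^{-1}(\tau-\tau_e)^2 .
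\end{equation*}
So $v[g_+]$ is $O(h^\infty)$ on the obstacle. It is an approximate solution across the edge, after which $g_+$ agrees with the reference profile up to $O(M^{-1})$.

The rays which hit the obstacle do so at times $\tau(\sigma)=\tau_e+O(h^{1/8})$. Thus the boundary value $b(\sigma)=g_-(\tau(\sigma),\sigma)$ is $O(h^\infty)$ outside $\sigma\leq\sigma_e-w/2$. There,
\begin{equation*}
h^{1/4}M^{-C}\leq\sin\alpha\lesssim h^{1/8} .
\end{equation*}
We end the incoming wave $v[g_-]$ at the obstacle. This is harmless, because it is negligible in $\Omega$ near $\tau=\tau_e$. We continue it on the reflected front, with the opposite sign and the amplitude $\widetilde\psi(\tau-t)b(\sigma)$. On this front, $q\gtrsim\sqrt h\,(1+(\tau-\tau(\sigma))/\sin\alpha)$. By \eqref{e:transport}, the error in the equation has $L^2$ norm at most
\begin{equation*}
M^C\sup\big(h\sin^{-3/2}\alpha+\sin^{1/2}\alpha\big)\leq h^{1/16}M^{C'} .
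\end{equation*}
At distance $\ell_*/2$ from the reflection, the reflected wave is a sum of $M^C$ pulses on dispersing fronts, with widths between $h^{3/8}M^{-C}$ and $h^{1/4}M^C$. Lemma \ref{l:wide} with $\delta=1/10$ bounds its contribution to $\chi U(t)$ by $M^Ch^{\beta'}$, where $\beta'>0$ does not depend on $\varepsilon_0$. For $\varepsilon_0$ small, all these terms are $O(M^{-1})$.

{\it The last leg.} By unitarity, the errors made at the successive edges only add up, to $O(M^{-1}\ln M)$. It remains to consider $v[g]$ at the stopping time. If the line has left $2B_0$, this wave propagates freely and never comes back.

Otherwise $J\gtrsim M$. By \eqref{e:Hs}, we may truncate $g$ to $|D_\sigma|\leq M^{1/2}$ at the cost of $O(M^{-s/4})$. Cut the result into pieces on $\sigma$-intervals $I$ of length $M^{-1/2}$. These are pulses on dispersing fronts, of widths between $c\sqrt h\,M^{1/2}$ and $h^{1/4}$. We apply Lemma \ref{l:wide} to each of them. The remainders have supports with bounded overlap, and $\sum_I|I|\sup_I|g|^2\lesssim\|g\|^2$ because $g$ is band-limited. Their sum is thus bounded by a positive power of $h$.
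\end{proof}

\subsection{Decay of the propagator}

Let $\Theta=\int\vartheta(t)U(t)\,dt$, where $0\leq\vartheta\in C_0^\infty(]-1,1[)$ has integral $1$. The main estimate is the following.

\begin{proposition}\label{p:prop}
There is $\beta>0$ such that $\|\chi U(2t_0)\Theta^2\chi\|\lesssim h^\beta$ for every $\chi\in C_0^\infty(\R^2)$.
\end{proposition}

The rest of this subsection is its proof.

\smallskip
{\it Reduction to a chart.} Write $1=\chi_0+\dots+\chi_N$, where, for $j\geq1$, $\chi_j$ equals $1$ near $\CO_j$ and is supported very close to it. For unit vectors $u,u'$, the quantity $\<\chi U(2t_0)\Theta^2\chi u,u'\>$ is the sum over $j$ of $\<w_-,w_+\>$, with
\begin{equation*}
w_-=U(t_1)\chi_jU(t_0)\Theta\chi u,\qquad w_+=U(t_1-t_0)\Theta^*\overline\chi u' .
\end{equation*}
Here $t_1=0$ if $j=0$, and $t_1=\ell_*/2$ otherwise. Thanks to $\Theta$, we have $((P-1)/h)^kw_\pm=O_k(1)$.

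By strict convexity, a ray starting in $\operatorname{supp}\chi_j$, $j\geq1$, is at distance $\gtrsim1$ from $\CO$ at the time $t_1$. Semiclassical singularities propagate along generalized rays \cite{MeSj}, so $w_-=O(h^\infty)$ near $\CO$. Outside $B_0$, each ray goes freely to infinity in at least one direction of time. Free propagation then shows that this region contributes $O(h^\infty)$.

By a microlocal partition of unity, it remains to estimate
\begin{equation}\label{e:pair}
\int\<\Op(a(s,\cdot))f_-(s),f_+(s)\>\,ds
\end{equation}
in each of finitely many charts, up to an error $O(h)$. Here $a(s,\rho)$ is a fixed symbol with small support. The function $f_\pm$ is $\psi_0(s)\CE^*w_\pm$, with $w_\pm$ microlocalized to the chart and $\psi_0$ a real cutoff. Since $\CE$ conjugates $hD_s$ to an elliptic multiple of $P-1$, all the $s$-derivatives of $f_\pm$ are bounded in $L^2$.

For $\|\varphi\|=1$ microlocalized in the chart, $\psi(s)=\<f_\pm(s),\varphi\>$ thus lies in a bounded set of test functions, and
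\begin{equation}\label{e:test}
\int|\<f_\pm(s),\varphi\>|^2ds=\<w_\pm,\CE(\psi_0\psi\otimes\varphi)\>+O(h^\infty) .
\end{equation}
This is $O(h^\infty)$ for $f_+$ if $\varphi$ defines a pulse on a beam, by Lemma \ref{l:wkb}. The same holds for $f_-$ and backward beams, by time reversal and the second part of that lemma. From now on, norms include the integration in $s$.

\smallskip
{\it Regular points.} Let $L=h^{-\delta}$ with $\delta>0$ small. Let $\CS_+(L)$ be the set of $\rho$ whose forward ray has a leg with
\begin{equation*}
J_r<L^3,\qquad d_r<\sqrt h\,L^{20},
\end{equation*}
where $J$ is the flat field. Define $\CS_-(L)$ in the same way with the backward ray. These sets increase with $L$. Around a point $\rho_0$, we use the coordinates $z=(z_1,z_2)=(\rho-\rho_0)/\sqrt h$ and the Weyl quantization in $z$. An {\it $L$-symbol} is supported in $|z|\lesssim L$ and has derivatives of order $k$ bounded by $C_kL^{-k}$.

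\begin{lemma}\label{l:holes}
Let $\rho_0\notin\CS_+(L)$. Let $X=\{|x|\leq L^{3/2};\ S(x)>L^{3/4}\}$, where $S$ is associated with the front of parallel rays $z=(x,0)$. There is a linear form $x(z)=z_1+z_2/b$, with $b\asymp1$, such that, for every $L$-symbol $a$,
\begin{equation*}
\one_{\R\setminus X(L^{-1/2})}(\Op(x))\Op(a)f_+=O(h^\infty) .
\end{equation*}
The same holds for $f_-$ if $\rho_0\notin\CS_-(L)$, with $-b\asymp1$ and the backward rays.
\end{lemma}

\begin{proof}
By Lemma \ref{l:lin}, the rays $|z|\lesssim L^2$ follow the ray of $\rho_0$ on all its legs with $J_r<L^3$, with comparable $d_r$. Let $\chi_*$ be a cutoff to $[-1,1]$, equal to $1$ near $0$.

Suppose first that the ray escapes with $J_r<L^3$ throughout. The states $\chi_*(z_1/L^2)e^{iz_1\xi}$, $|\xi|\leq L^{3/2}$, then lie on beams by Lemma \ref{l:dist}. By \eqref{e:test}, $\Op(a)f_+=O(h^\infty)$.

Otherwise, let $r_+\geq1$ be the first leg with $J_r\geq L^3$. Let $q^s$ be the Jacobi field of this ray which is constant on leg $r_+$ and satisfies $q^s(0)=1$. Reversing time in \eqref{e:rec}, we see that $q^s$ is positive and nonincreasing, with $-\partial_\tau q^s(0)\asymp1$. Moreover $|\partial_\tau q^s|/q^s+\partial_\tau J/J\lesssim1/\zeta$. The Wronskian of $q^s$ and $J$ is constant and comparable to $1$, so that
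\begin{equation}\label{e:wronsk}
q^sJ\gtrsim\zeta\ \text{ up to leg }r_+,\qquad q^s\asymp1/J_{r_+}\ \text{ on leg }r_+ .
\end{equation}
Let $(1,-b)$ be the direction whose Jacobi field is proportional to $q^s+L^{-3}J$. Then $b\asymp1$.

For $|x_0|\leq L^{3/2}$ with $x_0\notin X$, we claim that
\begin{equation*}
z=(x_0,0)+2L^2\sigma(1,-b),\qquad|\sigma|\leq1,
\end{equation*}
is a beam. Lemma \ref{l:lin} controls it up to the reflection which begins leg $r_+$. At this reflection, \eqref{e:der} and $d_{r_+-1}\geq\sqrt h\,L^{20}$ show that $\kappa/\sin\alpha$ has relative variation $O(L^{-15})$, with all its derivatives. Consequently, up to leg $r_+$,
\begin{equation*}
q\asymp\sqrt h\,L^2(q^s+L^{-3}J),
\end{equation*}
and the first three conditions of \eqref{e:beam} hold. By \eqref{e:wronsk}, $q^2\gtrsim hL\zeta$, so this part of the front contributes $O(T^2/L)$ to the integral in \eqref{e:beam}.

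At distance $\ell_*/2$ from the beginning of leg $r_+$, the term $L^{-3}J$ dominates. There the front is dispersing, with $q\asymp\sqrt h\,L^{-1}J_{r_+}\gtrsim\sqrt h\,L^2$. From this point on, its Jacobi field is comparable to $L^{-1}$ times that of the parallel front at $x_0$. The remaining sum $\sum J_r/d_r$ is thus $O(L^{-1}S(x_0))=O(L^{-1/4})$. Lemma \ref{l:dist} proves the claim.

By \eqref{e:test}, the scalar product of $f_+$ with $\chi_*(z_1/L^2)e^{-ib(z_1-x_0)^2/2}$ is therefore $O(h^\infty)$. The exponentials are the generalized eigenfunctions of $\Op(x)$. So, in the representation which diagonalizes $\Op(x)$, the function $\chi_*(z_1/L^2)f_+$ is negligible on $[-L^{3/2},L^{3/2}]\setminus X$. In this representation, the kernel of $\Op(a)$ is negligible unless $|x|\lesssim L$ and $|x-x'|<L^{-1/2}$. As $\Op(a)f_+=\Op(a)\chi_*(z_1/L^2)f_++O(h^\infty)$, the lemma follows.
\end{proof}

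We apply Lemma \ref{l:adm} and Proposition \ref{p:fup} to these sets in two ways. First, with $L^{1/2}$ as unit of length and $e^n\asymp L$, they are admissible. The future and past linear forms of Lemma \ref{l:holes} have a Poisson bracket comparable to $\pm1$. Hence, if $\rho_0\notin\CS_+(L)\cup\CS_-(L)$ and $a,\widetilde a$ are $L$-symbols,
\begin{equation}\label{e:reg}
|\<\Op(a)f_-,\Op(\widetilde a)f_+\>|\lesssim L^{-\beta(\delta)}\|\Op(a)f_-\|\,\|\Op(\widetilde a)f_+\|+O(h^\infty) .
\end{equation}
Second, with unit of length $1$ and $e^n\asymp L^{1/2}$, we get for all unit intervals $I$
\begin{equation}\label{e:meas}
|X(L^{-1/2})\cap I|\lesssim L^{-2\beta(\delta)} .
\end{equation}

\smallskip
{\it Singular points.}

\begin{lemma}\label{l:sing}
In any ball of radius $L^{-4A}$ of the chart, $\CS_\pm(L)$ is contained in the $C\sqrt h\,L^{20}$-neighbourhood of $O(\ln L)$ curves. These curves have curvature $O(L^C)$ and slope comparable to $\mp1$.
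\end{lemma}

\begin{proof}
We treat $\CS_+(L)$. Apply Lemma \ref{l:lin} with $\Lambda=L^3$ to the ray of the ball which has the most legs with $J_r<L^3$. On such legs, every ray of the ball runs along the resulting smooth family of broken lines. So $\CS_+(L)$ is contained in the union of $O(\ln L)$ sets $\{|p|\lesssim\sqrt h\,L^{20}\}$, where $p$ measures the distance to a tangency on one of the legs.

The second derivatives of $p$ are $O(L^C)$, and $|\partial_yp|\asymp J_r\gtrsim1$. The kernel of $dp$ corresponds to a Jacobi field which vanishes at the place of tangency. Following this field backwards with \eqref{e:rec}, we find that its curvature in the chart is comparable to $-1$.
\end{proof}

{\it Estimate of \eqref{e:pair}.} Let $L_2=h^{-\delta_2}$ and $L_1=h^{-\delta_1}$, with $0<\delta_1\ll\delta_2\ll1$. We decompose $a=\sum a_Q$ into $L_2$-symbols supported in cells $Q$ of size $\sqrt h\,L_2$, with bounded overlap. Let $\widetilde a_Q$ be an $L_2$-symbol equal to $1$ near $Q$. By almost orthogonality,
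\begin{equation}\label{e:sum}
\sum_Q\|\Op(\widetilde a_Q)f_-\|\,\|\Op(\widetilde a_Q)f_+\|\lesssim1 .
\end{equation}
The same holds for cells of size $\sqrt h\,L_1$.

Consider first the cells which meet both $\CS_+(L_2)$ and $\CS_-(L_2)$. The two families of curves in Lemma \ref{l:sing} are uniformly transversal, so there are at most $L_2^C$ such cells. By Lemma \ref{l:coh} and \eqref{e:test}, $\|\<f_+,\varphi_\rho\>\|_{L^2_s}\lesssim h^{\beta_0/2}$. Expanding in coherent states, we see that these cells contribute $O(L_2^Ch^{\beta_0/2})$. We fix $\delta_2$ so that this is $O(h^{\beta_0/4})$.

Now let $Q$ be disjoint from $\CS_+(L_2)$, the other case being symmetric. Decompose $a_Q$ into $L_1$-symbols. Those whose support avoids $\CS_-(L_1)$ are centred at points outside $\CS_+(L_1)\cup\CS_-(L_1)$. By \eqref{e:reg} and \eqref{e:sum}, their total contribution over all $Q$ is $O(L_1^{-\beta(\delta_1)})$.

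At the scale of $Q$, the curves of Lemma \ref{l:sing} are straight. So the remaining symbols can be grouped into $O(\ln L_1)$ symbols $a'$, each supported in a strip of positive slope and of width $O(L_1^{20})$ in the variable $z$. We work in the representation where the form $x$ given by Lemma \ref{l:holes} for $Q$ is diagonal. The strip is uniformly transversal to the kernel of $x$. After multiplication by a function $e^{i(cx^2+c'x)}$, the spectrum of $\Op(a')f_-$ therefore lies in an interval of length $O(L_1^{20})$, modulo $O(h^\infty)$. Bernstein's inequality and \eqref{e:meas} give
\begin{equation*}
\|\one_{X(L_2^{-1/2})}\Op(a')f_-\|\lesssim L_1^{10}L_2^{-\beta(\delta_2)}\|\Op(\widetilde a_Q)f_-\|+O(h^\infty) .
\end{equation*}
By Lemma \ref{l:holes}, $\Op(\widetilde a_Q)f_+$ is negligible outside $X(L_2^{-1/2})$. Using \eqref{e:sum}, the total contribution of the strips is $O(L_1^{11}L_2^{-\beta(\delta_2)})$. For $\delta_1$ small, this is a positive power of $h$. The proof of Proposition \ref{p:prop} is complete.

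\subsection{End of the proof}

Let $h=1/\re\lambda$, $\gamma=-\im\lambda\in[0,1]$ and $z=h^2\lambda^2$. We may assume that $\chi=1$ on a large ball. Let $u$ be an outgoing solution of $(P-z)u=v$ with the Dirichlet condition, where $v$ is supported well inside $\{\chi=1\}$. Let $\widetilde\chi$ be a cutoff equal to $1$ on a ball much larger than $\operatorname{supp}\chi$.

Away from $\CO$, $u$ is given by the free outgoing resolvent applied to a source supported in $\{\chi=1\}$. This has two consequences (see \cite[Chapters 3, 4 and 6]{DyZw}). First,
\begin{equation*}
\|\widetilde\chi u\|\lesssim\|\chi u\|+h^{-1}\|v\| .
\end{equation*}
Second, $F=[P,\widetilde\chi]u$ is microlocalized on rays which leave $\operatorname{supp}\chi$ behind and never meet $\CO$. Thus $\|\chi U(t)F\|=O(h^\infty)(\|\chi u\|+\|v\|)$ for $0\leq t\leq3t_0$.

Since $(P-z)\widetilde\chi u=v+F$, Duhamel's formula gives, for these times,
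\begin{equation*}
\chi U(t)\widetilde\chi u=e^{-it(z-1)/2h}\chi u+O(Th^{-1})\|v\|+O(h^\infty)\|\chi u\| .
\end{equation*}
Here $e^{-it(z-1)/2h}=e^{-\gamma t}(1+O(hT))$. We average over $t$ near $2t_0$ with the weight $\vartheta*\vartheta$. Proposition \ref{p:prop}, applied with a larger cutoff, then yields
\begin{equation*}
h^{2C_0\gamma}\|\chi u\|\lesssim h^\beta\|\chi u\|+Th^{-1}\|v\| .
\end{equation*}
Take $\gamma_0=\min(1,\beta/4C_0)$. For $\gamma\leq\gamma_0$ and $h$ small, the first term on the right is absorbed, and
\begin{equation*}
\|\chi u\|\lesssim|\ln h|\,h^{-1-2C_0\gamma}\|v\| .
\end{equation*}
With $v=0$, this shows that $u=0$, so $\lambda$ is not a resonance. With $u=R(\lambda)f$ and $v=h^2f$, it gives \eqref{e:main} with $C_1=2C_0$. Theorem \ref{t:main} is proved.

\end{document}
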